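\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\SLtwo}{SL_2}
\DeclareMathOperator{\End}{End}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\cc}{\mathcal{C}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title{The largest degree of a basic invariant\\ of a binary form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the largest degree of a basic invariant of the binary form of
degree $n$ is asymptotic to $n$ for even $n$, and to $2n$ for odd $n$.
\end{abstract}

\section{Introduction}
{\bf Basic invariants}\\[1pt]
Let $V_n$ be the space of complex binary forms of degree $n$, and let
$\beta(n)$ be the largest degree in a minimal homogeneous generating set of
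$\oo(V_n)^{\SLtwo}$. Gordan \cite{Go} showed that $\beta(n)$ is finite.
For $n=5,\ldots,10$ its values are $18$, $15$, $30$, $10$, $22$, $21$;
for the last two see Brouwer \& Popoviciu \cite{BP9,BP10}.
Jordan \cite{Jo} proved $\beta(n)=O(n^6)$, cf.\ Weyman \cite{We}.
His bound is still the one in use (see, e.g., Han \cite{Ha}),
and we know of no better published one. In \cite{BP10} the degrees are
bounded by means of a system of parameters. With the parameter degrees
conjectured by Dixmier \cite{Di} that method would give $O(n^2)$.
Here we find the true asymptotic size of $\beta(n)$.

\begin{theorem}\label{main}
There is an absolute constant $\eta>0$ such that for $n\ge3$
\begin{alignat*}{2}
n-1&\le\beta(n)\le n+O(n^{1-\eta})&\qquad&\text{if $n$ is even,}\\
2n-2&\le\beta(n)\le 2n+O(n^{1-\eta})&&\text{if $n$ is odd.}
\end{alignat*}
\end{theorem}

The lower bounds are well known, cf.\ \cite{Di,Ka}. The form $x^{n-1}y+y^n$
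has distinct roots, so some basic invariant does not vanish on it. Since the
two monomials have weights $n-2$ and $-n$, the degree of that invariant is
a multiple of $n-1$ or $2n-2$, respectively.
Our $\eta$ is very small, and we learn nothing new about small $n$.
We do not know whether the error term is in fact bounded.

\medskip\noindent
{\bf Zero sums}\\
For the diagonal torus the upper bound is easy (Lambert \cite{La}). The weights
in an invariant monomial can be ordered so that all partial sums lie in $(-n,n]$,
and if a partial sum repeats, the monomial factors.
We carry this argument over to $\SLtwo$. The difficulty is that a basic
invariant does not come with a torus. Sections \ref{small} and \ref{root}
produce a first fixed point of such a torus, as a common root of many
covariants, and Section \ref{second} produces the other one. In Section
\ref{read} we show that only few weights occur with respect to these two points,
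and in Section \ref{end} we count partial sums.

\medskip
Throughout, $n$ is large, $\lambda=(\log n)^3$, and $A\lesssim B$ means
$A\le B(\log n)^{O(1)}$. We omit integer parts where they do not matter.

\section{Graphs and states}\label{states}
A {\it graph} on forms of degrees $b_i$ is a loopless multigraph in which
vertex $i$ has valency at most $b_i$. Its {\it order} $t$ is the total unused valency.
The corresponding bracket monomial is an equivariant map
$\bigotimes V_{b_i}\to V_t$, and these maps span the multilinear covariants.
Join the unused valencies to one extra vertex and put all vertices on a circle.
Then the graphs without crossings form a basis, also over $\Z$ (Kempe \cite{Ke}).
By Clebsch--Gordan we have:
\begin{itemize}
\item[(G)] Given a partition of its vertices, a graph is a linear combination of
composites, in which one first applies to each class a graph of order at most
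that of the induced subgraph, and then applies a graph to the resulting forms.
\end{itemize}

\begin{lemma}\label{atoms}
If all $b_i\le b\le n^2$, every graph is a linear combination of graphs
all of whose components have order at most $\lambda b$.
\end{lemma}
\begin{proof}
(Cf.\ the bound on orders in \cite{GY}.) Stroh's theorem \cite{St} says that a graph
with $D<2^{k-1}-1$ edges on $k$ forms of degrees at least $D$ is a combination
of disconnected graphs. Indeed, a functional that kills the latter is a polynomial
of degree $D$ on the hyperplane $\sum x_i=0$ that is divisible by all partial sums.

It suffices to write a crossing-free graph of order more than $\lambda b$ in terms of
disconnected graphs. Put $k=\lceil3\log_2n\rceil$. Cut the circle into $k$ arcs,
each with unused valency at least $3kb$, making each cut just after a vertex with
unused valency. At most $b$ edges pass a cut. Apply (G) to the arcs.
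The outer graphs have at most $kb$ edges, on forms of degree at least $kb$,
and Stroh's theorem applies.
\end{proof}

A {\it factor} of {\it length} $b$ and {\it centre} $c$ is a graded space with
basis $e_w$ $(w=c-b,\,c-b+2,\ldots,c+b)$ and raising operator $Ee_w=e_{w+2}$.
Thus it is $V_b$ with its weights shifted by $c$. A factor of length 0 is a
{\it scalar}, and we identify it with its weight. A factor of centre 0 and length
in $[1,n]$ is a {\it form}. For a set $A$ of factors let $M_A$ be their tensor product,
$c(A)$ the sum of their centres, and $H(A)$ the weight zero part of $M_A/EM_A$.
This space is dual to that of the multilinear covariants of order $c(A)$.

A {\it state} on a set $I$ of factors is a nonzero $Q\in H(I)$. It {\it splits} along
$A\subset I$ if its natural image in $H(A)\otimes H(I\setminus A)$ is nonzero,
and is {\it primitive} if it splits along no proper nonempty subset.
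Every state splits along any set of scalars with sum zero.

Suppose there is a basic invariant of degree $d$. Some nonzero functional on the
invariants of degree $d$ kills all products. It gives a symmetric primitive state
on $d$ copies of $V_n$. We shall modify this state, and call an original factor
{\it free} as long as it has not been touched.

A graded map from $M_A$ to a new factor that commutes with $E$ either {\it kills} $Q$
or gives a new state, and it creates no new splittings. We use two such maps.
We {\it merge} $A$ by applying a graph of order $t$; the new factor has length $t$ and
centre $c(A)$. If this can be done without killing $Q$, then $A$ {\it takes order} $t$.
We {\it truncate} a factor at $w$ by dividing out the weights larger than $w$.

The {\it leading weight} of a factor is the least $w$ for which truncation at $w$ does not
kill $Q$. If it is at least $w$, then $Q$ lifts to a state in which the factor is
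replaced by its part of weight $\ge w$. We call this {\it dividing} the factor.
(Think of dividing a form by a power of a linear form.)

\begin{lemma}\label{divide}
Let $A'$ be obtained from $A$ by replacing a factor of length $b$ by its part of
weight $\ge w$. Then $H(A')\to H(A)$ is injective if $c(A)\ge b$,
and also if $w$ is the top weight and $c(A)\ge0$.
\end{lemma}
\begin{proof}
The kernel is a quotient of the kernel of $E$ on the weight $-2$ part of $M_A/M_{A'}$.
If $c(A)\ge b$, this module is a direct sum of factors with nonnegative centres,
so that kernel is zero. The second claim says that, for $c\ge0$, the projection
$V_b\otimes V_{b+c}\to V_c$ is nonzero on the top vector times the bottom vector.
\end{proof}

So division creates no splitting along $A$ when the side that contains the factor has
centre at least $b$. To {\it fix} a factor is to divide and then truncate it at its
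leading weight, so that it becomes a scalar. If this weight is the top weight we speak of
{\it contraction}, and then centre $\ge0$ suffices.

Lemma \ref{divide} also gives {\it persistence}: a map that kills $Q$ still kills the state
after these operations have been applied to other factors, provided that the total centre,
computed after the map, satisfies the hypothesis of the lemma.
This proviso will always hold, since we divide only when the total centre is much larger
than the lengths involved, and contract only when it is nonnegative.

A set of factors is {\it coherent} if the only order that it takes is the sum of its lengths.

\begin{lemma}\label{tools}
Let $A$ be a set of $r$ factors of length at most $b\le n^2$.
\begin{itemize}
\item[(i)] By merging subsets, $A$ can be turned into a coherent set with lengths at most
$\lambda b$, whose total length is the least order taken by $A$.
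\item[(ii)] If $A$ takes order $t$, then it can be partitioned into sets of size at most
$\delta$, and these can be merged to total length at most $t+6br/\delta$, so that $A$
still takes order $t$.
\item[(iii)] If all lengths are at least $b'$, and all transvectants of index at least $b'/10$
of two members kill $Q$, then $A$ takes no order below $0.6\,rb'$.
\item[(iv)] If $A$ contains all nonscalar factors, there is a graph of order $c(I)$ on $A$,
with components of order at most $\lambda b$, that does not kill $Q$.
Any of the components that consist of forms can simultaneously be merged and truncated
to scalars, equal to minus their orders. We call these components {\it atoms}.
\item[(v)] If $A$ is coherent, all centres in $I$ are zero and $Q$ is primitive, then all
members of $A$ can be contracted, and the result is primitive.
\end{itemize}
\end{lemma}
\begin{proof}
Parts (i) and (iv) follow from Lemma \ref{atoms}. For (ii) and (iii) take a crossing-free
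graph that does not kill $Q$. It is outerplanar on $A$. So it has at most $2r$ adjacent pairs,
which gives (iii). It has tree-width at most 2, so that after removal of at most $3r/\delta$
vertices all components have size at most $\delta$, and (G) gives (ii).
In (v) the state lies in $H(V_L\otimes M_{I\setminus A})$, where $L$ is the total length.
It is represented by the top vector of $V_L$ times a vector of weight $-L$.
For each subset of $I$, apply the second case of Lemma \ref{divide} to the Cartan
component of its intersection with $A$.
\end{proof}

Let $R$ be coherent of total length $L$, and let $X$ be the set of the other nonscalar factors.
Then $Q$ is represented by the bottom vector of $M_R$ times some $q\in M_X$, and $q$ is
unique modulo $E^{L+1}M_X$. The {\it level} of a vector is the largest $t$ such that it lies
in the image of $E^t$. The level $t$ of $q$ is also called the level of $R$.
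If $R$ is merged, its leading weight is $2t$ above its lowest weight.
The least order taken by $X$ is $c(I)-L+2t$. Hence, by persistence:
\begin{itemize}
\item[(L)] If the members of $R$ are fixed one by one, the sum of the resulting scalars
exceeds the sum of the lowest weights by at least $2t$.
\end{itemize}

\section{Lemmas on zero sums}

\begin{lemma}\label{lambert} {\rm (Lambert \cite{La})}
A list of $b$ integers from $[1,a]$ and $a$ integers from $[-b,-1]$ has a nonempty
sublist with sum zero.
\end{lemma}
\begin{proof}
Add a positive term when the sum so far is $\le0$, and a negative one otherwise.
The sums lie in $(-b,a]$, and one repeats before we run out of terms.
\end{proof}

\begin{lemma}\label{sunflower} {\rm (cf.\ Erd\H os \& S\'ark\"ozy \cite{ES})}
A list of $r$ integers from $[1,K]$ has $\Omega(r/\log^2K)$ disjoint nonempty sublists,
of $O(\log K)$ terms each, with equal sums.
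\end{lemma}
\begin{proof}
Put $s=\lceil\log K\rceil$. At least $\binom rs/(sK)$ sublists of size $s$ have the same sum.
More than $s!\,k^s$ sets of size $s$ contain a sunflower with $k$ petals \cite{ER}.
Take the petals.
\end{proof}

By the Steinitz lemma \cite{GS}, a list of vectors in $\mathbb R^k$ with $j$-th coordinates
bounded by $K_j$ can be cut into any number of classes so that in each class the $j$-th
coordinate sum is within $O(kK_j)$ of the average. We call this {\it sharing evenly}.

\begin{lemma}\label{diverse}
Let $K$ be large. Suppose that a list of integers from $[-K,K]$ with sum zero has $r\le K$
distinguished terms, among which no value occurs more than $h\le r^3K^{-2}\log^{-20}K$ times.
Then some sublist with sum zero contains at least $r/\log^4K$ distinguished terms,
and misses at least as many.
\end{lemma}
\begin{proof}
Up to a change of sign, $r'=\Omega(r/\log K)$ distinguished terms lie in one interval
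$[B,2B)$, and $B\ge r'/h$. Call them good. From a quarter of them Lemma \ref{sunflower} gives
$k=\Omega(r'/\log^2K)$ disjoint sublists with the same sum $b=O(B\log K)$.

From the other terms make $l=\lfloor kB/10K\rfloor$ disjoint lots. For each lot take negative
terms with sum in $[-5K,-4K]$, then good terms until the sum is in $[-4B,-2B)$, and then one
last good term. A lot has sum in $[-3B,0)$, and has between $K/2B$ and $5K/B$ good terms.
More than $r'/2$ good terms stay available, and distinct good values are distinct mod $b$.
So we can choose the last terms greedily in such a way that no residue mod $b$ is the sum of
more than $h'=\lceil3lh/r'\rceil$ lots.

In an abelian group, a zero-sum free set of $j$ elements has at least $j^2/9$ nonempty subset
sums (Olson \cite{Ol}), and for a zero-sum free list the number of such sums is superadditive
over a partition (Scherk \cite{Sc}). So $l/2$ lots without a zero sum mod $b$ would have at least
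$l^2/36h'$ sums, and by the assumption on $h$ this exceeds $b$. Removing zero sums repeatedly,
we find at least $l/2$ lots with total $-jb$, where $j\le3l\le k$. Add $j$ sublists with sum $b$.
\end{proof}

\begin{lemma}\label{order}
Let a list of integers from $[-n,n]$ with sum zero be given, together with three partitions,
each refining the next. The list can be ordered so that all partial sums lie in $(-n,n]$,
and at each moment only $O(1)$ classes are {\it open}, that is, begun but not finished.
\end{lemma}
\begin{proof}
Call a sublist with sum $u\in[-n,n]$ a unit if, whenever $h$ and $h+u$ lie in $(-n,n]$, it can be
run through from height $h$ without leaving that interval. Single terms are units.
Going from fine to coarse, we write each class as a sequence of units that are all $\ge0$ or all $\le0$.

Concatenate the sequences of its subclasses into a nonnegative and a nonpositive queue.
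Starting at height 0, take from the first queue at heights $\le0$ and from the second at heights $>0$,
until the queue needed is empty. What was taken has the same sign as what is left.
It is a unit: from any height follow the same rule, and when one of its two queues is
used up the height moves monotonically to its final value. So it can serve as the first unit of the class,
followed by what is left. At most three subclasses are open at any moment.
Finally, apply the rule to the whole list.
\end{proof}

\section{Finding covariants of small order}\label{small}
For a nonzero binary form $g$ and a linear form $\ell$, let $w_\ell(g)$ be twice the multiplicity
of $\ell$ in $g$, minus $\deg g$. We shall often use the following fact, which holds because
all coefficients of a highest or lowest weight vector in $V_b\otimes V_{b'}$ are nonzero.
\begin{itemize}
\item[(C)] If $|b-b'|\le|w+w'|$, the projection $V_b\otimes V_{b'}\to V_{|w+w'|}$ is nonzero on
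$e_w\otimes e_{w'}$.
\end{itemize}

\begin{lemma}\label{points}
There are $\delta_0$ and $\eps_0>0$ such that the following holds for large $a$. If a set of nonzero
binary forms with degrees in $[0.9a,a]$ annihilates all joint covariants of degree $\delta\le\delta_0$
and order at most $0.92a/\delta$, then there is an $\ell$ with $w_\ell(f)\ge\eps_0a$ for all $f$ in the set.
\end{lemma}
\begin{proof}
Take a sequence of counterexamples with $a,\delta_0\to\infty$ and $\eps_0\to0$, and take limits along
an ultrafilter. Let $\cc_\delta$ consist of the sequences of nonzero forms that are sums of transvectants
of values of covariants of degree $\delta$ with arbitrary forms of degree $o(a)$. A nonzero transvectant of
members of $\cc_\delta$ and $\cc_{\delta'}$ lies in $\cc_{\delta+\delta'}$, and
\begin{equation}\label{lower}
\lim\,(\deg g)/a\ge0.92/\delta\qquad(g\in\cc_\delta).
\end{equation}

{\it A first root.} Let $g$ be any form, and let $q$, of order $2j$, be its last nonzero transvectant
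with itself. Let $U_i$ be the sum of the components $V_0,V_2,\ldots,V_{2i}$ of $\End V_{\deg g}$.
The apolar pairing of $ug$ and $u'g$ vanishes on $U_i\times U_{i'}$ for $i+i'<j$, and for $i+i'=j$ it
induces a catalecticant of $q$. If $r$ is the least order of a constant coefficient operator that kills $q$,
then this catalecticant has rank $\min(2i+1,2i'+1,r)$. The sum of these ranks is at most $\deg g+1$.
So $r$ is bounded when $j$ is at least a constant times $\deg g$. Omitting a linear factor from the
operator, we get an operator of bounded order that maps $q$ to a nonzero power of a linear form.
By \eqref{lower} this applies to any of the given forms, and so $\cc_2$ contains a power of some $\ell$.

Let $\Gamma_\delta$ be the set of limits of $w_\ell(g)/a$ for $g\in\cc_\delta$. By (C), applied to two copies of
$g$, and \eqref{lower}, its elements have absolute value at least $0.23/\delta$.
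Now $\Gamma_2$ has a positive element, $\Gamma_1$ has a negative one, and
$\Gamma_\delta+\Gamma_{\delta'}\subset\Gamma_{\delta+\delta'}$.
It follows that each $\Gamma_\delta$ is finite. For otherwise it has two pairs of elements with differences
$t_1,t_2>0$, where $t_2$ and $t_1/t_2$ are arbitrarily small. Form a bounded negative sum of
$O(1/t_2+t_2/t_1)$ elements, using the smaller element of each pair often enough, and exchange smaller for larger
elements until the sum lies in $[-t_1,0]$. This contradicts the lower bound just found.

{\it A second root.} By (C) there is a $g\in\cc_2$ that is not divisible by $\ell$. Let $p$ be its transvectant
$(g,\ell^k)_k$ of order $\rho a$, with $\rho>0$ small. A covariant of $g$ and $\ell$ of degree $O(a)$ in $\ell$
becomes, after multiplication by a suitable power of $\ell$, a covariant of $g$ and of boundedly many copies of
the power of $\ell$ found above. In this way the nonzero $(p,p)_t$ give elements of one $\Gamma_\delta$, with $\delta$
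independent of $\rho$. These lie within $4\rho$ of each other, so they coincide.
Hence the last nonzero $(p,p)_t$ has $t=o(a)$, and has multiplicity $o(a)$ at $\ell$.
The first step, applied to $p$, now gives a power of some $\ell'$ independent of $\ell$, with exponent of order $a$.

Expand a given form $f$ in monomials in $\ell,\ell'$. Each nonzero coefficient, multiplied by suitable powers of
$\ell'$ and $\ell$, lies in one fixed $\cc_\delta$, and its $w_\ell$ is the weight of the monomial plus a constant.
As $\Gamma_\delta$ is finite, $f$ has only $o(a)$ terms. Each term is obtained from $f$ by a polynomial of degree $o(a)$
in the weight operator, and so lies in $\cc_1$.

Since neither $\ell$ nor $\ell'$ satisfies the conclusion, there are such terms with limit weights $u$ and $-v$,
where $0<u,v\le1$. By (C), applied first to pairs, there is for large $r,s$ an element of $\cc_{r+s}$ of limit
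degree $|ru-sv|$. By Hurwitz's approximation theorem there are arbitrarily large $r,s$ with
$(r+s)|ru-sv|\le(u+v)/\sqrt5+o(1)<0.9$. This contradicts \eqref{lower}.
\end{proof}

What matters in the next result is that $0.95<1$. The reduction mod $p$ is modelled on the proof of the
Brian\c con--Skoda theorem in \cite{HH}.

\begin{proposition}\label{gain}
There are constants $\delta_0$, $r_0$ and $\mu>0$ with the following property. If in some state $r\ge r_0$ factors of
length at most $b$ take an order at most $\mu rb$, then, for some $1\le\delta\le\delta_0$, some $\delta$ of them
take an order at most $0.95b/\delta$.
\end{proposition}
\begin{proof}
For bounded $b$ the multilinear covariants are spanned by graphs with components of bounded size (finite generation
and polarization). If $\mu$ is small, one component has order 0. So let $b$ be large. We may assume that all lengths
exceed $0.95b$.

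Fix a large $a$, and consider $a+1$ generic forms of each degree in $[0.9a,a]$. Let $\mathfrak a$ be the ideal
generated by the coefficients of the covariants named in Lemma \ref{points}. By that lemma, a basic covariant of degree $k$
and order below $\eps_0ak$ vanishes on the zero set of $\mathfrak a$, so is nilpotent mod $\mathfrak a$.
Therefore all covariants of degree $k\ge r_1$ and order at most $\eps_0ak/2$ vanish mod $\mathfrak a$, for some $r_1$. Polarizing, we find:
\begin{itemize}
\item[$(*)$] A graph of order at most $\eps_0ak/2$ on $k\ge r_1$ forms with degrees in $[0.9a,a]$ is a combination of graphs in
which some $\delta\le\delta_0$ vertices induce a subgraph of order at most $0.92a/\delta$.
\end{itemize}

Take $\mu\le\eps_0/100$ and $r_0=2r_1$. By Lemma \ref{tools}(ii) with $\delta=1/\mu$, and averaging, we may assume that $r\ge r_0$ is bounded,
and that the order is at most $7\mu rb$. Choose a prime $p$ with $a-1\le b/p\le a$. It suffices to show that the graphs with an induced
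subgraph of the required size and order span the covariants of this multidegree and order mod $p$.

The bracket ring on our $r$ vertices and the extra one is finite over $2r-1$ linear combinations of brackets, and this remains so
mod $p$, with module generators of bounded degree. Hence mod $p$ each graph is a combination of graphs $\Gamma_1^p\Gamma_2$ in which
$\Gamma_2$ has at most $2rp$ edges. Discard the at most $4r/\sqrt a$ vertices of valency more than $p\sqrt a$ in $\Gamma_2$.
The others have valency in $[0.9a,a]$ in $\Gamma_1$, and induce in $\Gamma_1$ a subgraph of order at most $7\mu ra+4r\sqrt a$.
Rewrite $\Gamma_1$ by (G) and $(*)$. Only finitely many rational identities are involved, so they hold mod $p$, and we can raise them
to the $p$-th power. In each resulting graph some $\delta$ vertices induce order at most $p(0.92a/\delta+\delta\sqrt a)\le0.95b/\delta$.
\end{proof}

We also need covariants whose order is not too small.

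\begin{lemma}\label{flex}
Let all centres be zero, and let the state be symmetric in at least $2m\delta$ free factors, where $m\le n$. Let $\tau\le n/2$.
Suppose that $m$ times we merge at most $\delta$ free factors, each time to the largest possible order that is at most $\tau$.
Then each order $J\le\tau/2$ occurs $O(n^2/\tau^2)$ times.
\end{lemma}
\begin{proof}
The orders do not increase. Suppose that $J$ occurs $k$ times, and consider the state just before the first time.
Let $A$ be the quotient of $\oo(V_n)$ by the polynomials whose contraction with free factors kills it, and let $f$ be the generic form.
All covariants of degree at most $\delta$ with order in $(J,\tau]$ vanish over $A$. There are transvectants $q_1,\ldots,q_k$ of order $J$,
of $f$ with covariants $g_i$ of degree below $\delta$, and values $x_i=q_i(z_i)$, with $x_1\cdots x_k\ne0$ in $A$.
Put $D(i,t)=\dim x_1\cdots x_iA_t$. We claim that
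\[
(\tau/8)^2\,D(i,t)\le(n+1)\,D(i-1,t+1).
\]
Choose $P\subset x_1\cdots x_{i-1}A_t$ of dimension $D(i,t)$ on which $x_i$ is injective. Then $q_i(z)$ is injective on $P$ for general $z$.
Let $U$ be the sum of the components of $\End V_n$ of order at most $\tau/4$. It suffices to show that $u\otimes p\mapsto(uf)p$ is injective on $U\otimes P$.
Let $\sum u_j\otimes p_j\ne0$ be in the kernel, let $e$ be the highest order that occurs in it, and let $\bar u_j\in V_e$ be the component of $u_j$.
Then $\sum(u_jf\otimes g_i)p_j=0$. As $f\otimes g_i$ has no components with order in $(J,\tau]$, the component of order $e+J$ of this sum is
a nonzero multiple of $q_i(z)\sum\bar u_j(z)p_j$. This is not zero, and the claim follows.

Since $D(k,0)=1$, we get $(\tau^2/64(n+1))^k\le D(0,k)\le(2en/k)^k$.
\end{proof}

\section{Finding a common root}\label{root}
A primitive state is {\it plain} if all its factors are forms or positive scalars. We write $N$ for the sum of the scalars.
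A {\it reservoir} of size $m$ and bound $c_0$ is a set of $m$ scalars in $[c_0/2,c_0]$.
In the next two lemmas it is understood that at least one form takes no part.

\begin{lemma}\label{clean}
Let a plain state have a reservoir of size $m\ge\lambda^2b$ and bound $c_0$. Let $\cc$ be a collection of graphs of order at most $b\le n$ on sets of forms.
Then at most $\lambda b+2c_0$ disjoint members of $\cc$, together with $O(\lambda b)$ scalars of the reservoir, can be replaced by one scalar at most $b+c_0$,
in such a way that the state stays plain, and every member of $\cc$ disjoint from these either kills it or gives a factor with positive leading weight.
\end{lemma}
\begin{proof}
Repeatedly merge and fix a member of $\cc$ with least leading weight, as long as this weight is $\le0$. The weights do not decrease.
Let $Z$ be the set of merged factors, and $-W$ the sum of the weights.

Suppose that $W$ reaches $(c_0+1)\lambda b$, and stop at that moment. The remaining forms take order $N-W$. By persistence they also do so
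if the members of $Z$ are only merged and not fixed. In that primitive state merge the remaining forms to order $N-W$, and make $Z$ coherent
by Lemma \ref{tools}(i), of total length $J$. Its level is $t=(J-W)/2$, and the state is represented by $E^t$ times the bottom vector of $M_Z$,
tensored with the bottom vector of the remaining factor. So members of $Z$ of total length up to $J-t\ge W$ can be truncated to their lowest weights.
This gives $c_0$ scalars in $[-\lambda b,-1]$, and Lemma \ref{lambert} contradicts primitivity. Hence $W=O(c_0\lambda b)$.

Among the factors fixed at weight $w$, pair off those whose lengths differ by at most $2|w|$. At most $b/(2|w|+1)+1$ stay single,
and at most $\lambda b$ for all $w$ together. When weight $w$ is reached, both members of a pair have leading weight at least $w$.
So, by (C), fixing them has the same effect as merging them to order $2|w|$ and truncating to the scalar $2w$.
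By persistence these maps, for all pairs together, do not kill the original state. So there is no pair with $w=0$, and by Lemma \ref{lambert}
there are fewer than $c_0$ pairs.

Finally, merge the fixed factors with reservoir scalars whose sum lies in $[W+b,W+b+c_0]$. Any set that contains all of these had centre at least $b$
at each division, so the new state is primitive.
\end{proof}

\begin{lemma}\label{climb}
Let a plain state have a reservoir of size at least $\lambda^2b$ and bound $c_0\le\lambda b$, and let $Y$ be a set of $M\ge\lambda^2b$ forms of length at most $b$.
Using $Y$ and $O(\lambda b)$ scalars of the reservoir we can obtain a plain state with a new reservoir, of size $M/\lambda$ and bound $c_1=O(b)$, and with further new scalars of sum $O(bc_1+c_0)$.
Each member of the new reservoir is obtained by merging and contracting two members of $Y$.
\end{lemma}
\begin{proof}
By Lemma \ref{clean} we may assume that all leading weights in $Y$ are positive. Set aside old scalars with sum in $[b,b+c_0]$.
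Let $w$ be the least leading weight in what is left of $Y$. If two members whose lengths differ by at most $2w$ can simultaneously be truncated at $w$, merge them to order $2w$.
By (C) and Lemma \ref{divide} this does not kill the state, and the new factor can be contracted. If there is no such pair, fix members of leading weight $w$
as long as there are any, and merge them with the scalars set aside. There are at most $b/(2w+1)+1$ of these, with sum $O(b)$, and afterwards $w$ has increased.
The state stays plain, and only $O(\lambda b)$ members of $Y$ are lost. Stop as soon as a dyadic interval contains $M/\lambda$ contracted pairs.
\end{proof}

Fix $\gamma\in(0,1)$ with $1.01^{2+2\gamma}\delta_0^\gamma\le1/0.95$.

\begin{proposition}\label{reservoir}
Fix $y>0$. In a plain state without scalars, let $Y$ be a proper subset of $M$ forms of length at most $B\le n$, where $n^{1-\gamma/4}\le M\le n^2$.
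Let $S\ge1$ satisfy $MS^\gamma\ge n^yB$. By operations on $Y$ we can reach a plain state with one of the following.
\begin{itemize}
\item[(a)] No scalars, and $\gtrsim M/S$ forms of length at most $b$, where $B/S^{1+\gamma}<b\le B$, such that any $r\ge r_0$ of them take only orders above $\mu rb$.
(So $S>1$.)
\item[(b)] A reservoir of size $\gtrsim M/S$, each member of which is obtained by merging and contracting $O(S)$ members of $Y$, and two members if $S=1$.
There are $\lesssim M/S$ scalars. They are $\lesssim B/S^{1+\gamma}$, except for one, the waste, which is $\lesssim n^{-y}N$.
\end{itemize}
\end{proposition}
\begin{proof}
Give each member of $Y$ mass 1. We keep a set of live forms. Each has a mass $\sigma$ that is a power of $1.01$, is made of at most $\sigma$ members of $Y$,
and has length at most $b_\sigma=B\sigma^{-1-\gamma}$. At stage $\sigma=1,\,1.01,\,1.01^2,\ldots$ all live masses lie in $[\sigma,2\delta_0\sigma]$.
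First set aside a set $Y_\sigma$ of $M/\sigma\lambda$ live forms. Then, whenever $\delta\le\delta_0$ live forms of mass $\sigma$ take an order at most $0.95b_\sigma/\delta$,
merge them, and give the result the least allowed mass $\ge1.01\delta\sigma$. The choice of $\gamma$ preserves the bound on lengths.
If fewer than $M/\sigma\lambda$ live forms of mass $\sigma$ remain, set them aside as well and go to the next stage. Otherwise stop.

Lengths are positive, so $\sigma\le n^{1-\gamma/2}$ while there are live forms. The live mass stays above $M/2$, so we do stop.
Take $M/\sigma\lambda\ge r_0$ of the remaining forms. By Proposition \ref{gain}, any $r\ge r_0$ of them take only orders above $\mu rb_\sigma$. If $\sigma<S$ we have (a).

Otherwise Lemma \ref{tools}(i),(v) turns these forms into $\gtrsim M/\sigma$ scalars, each at most $\lambda b_\sigma$, and a dyadic class of them is a reservoir.
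Since $M/\sigma\ge n^yb_\sigma$ for all $\sigma\ge S$, we can apply Lemma \ref{climb} to $Y_\sigma,Y_{\sigma/1.01},\ldots$, down to the first stage $\ge S$.
Each time the further new scalars have sum $\lesssim n^{-y}$ times that of the two reservoirs involved. Merge them all into the waste.
\end{proof}

In case (b), if the other scalars are at most $n/2$, we may assume that the waste is also at most $n/2$. Indeed, if it is larger, the atoms can be divided into
$\gtrsim n^y$ sets whose total order exceeds the waste by at most $\lambda n$. Truncate the atoms of one such set, merge them with the waste, and add the largest other scalars
until the sum is positive. By averaging, we lose only a fraction $\lesssim n^{-y}$ of the reservoir and of each of a bounded number of prescribed sets of forms.

We also get a first bound: for each fixed $\xi\in(0,1)$ and large $n$ we have $d\le2n^{1+\xi}$. Otherwise take $M=n^{1+\xi}$, $B=n$ and $S=1$.
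We find a reservoir of size $\gtrsim n^{1+\xi}$ and bound $c_0$, and at least $N/\lambda n\ge c_0$ atoms. This contradicts Lemma \ref{lambert}.

\section{Finding a second root}\label{second}
From now on $n\le d\le2n^{1+\xi}$. Put $\kappa=3/\gamma$. We choose constants $C_1$, $C$ and $\zeta/\xi$, in this order, each large in terms of the earlier ones,
and finally $\xi$ small. In type S below the constants in $O(y)$ do not depend on $C_1$, $C$ or $\zeta/\xi$. In type L they may depend on $C$, but not on $\zeta/\xi$.

\begin{proposition}\label{frame}
For some $y\in\{\xi,\zeta\}$ the initial state can be turned into a state whose factors are scalars, a coherent set $R$, a set $X$ of forms, and a further set $X_0$.
The set $R$ has total length $L=n^{2-O(y)}$ and level at most $L/100$. The set $X$ contains at least $d(1-n^{-y/2})$ free factors, and $X_0$ has total length at most $\eps=n^{-y}L$.
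All weights are $\lesssim n$ in absolute value, and one of the following holds.

\smallskip\noindent
{\rm Type S.} $X_0$ is empty. The scalars and the lowest weights of the members of $R$ are nonnegative, with sum $\lesssim n^{2-Cy}$. They are $\lesssim n^{1-y}$, except for one scalar, which is at most $n/2$.
There are one or two marked sets of $\gtrsim L/n$ scalars. A set of factors is called {\it admissible} if both it and its complement contain $n^{0.95}$ members of each marked set.
We put $\theta=n^{C_1y}$, and no scalar is called ordinary.

\smallskip\noindent
{\rm Type L.} $y=\xi$. Certain positive scalars, each at most $\lambda n$ and with sum $N$, are called {\it ordinary}. The other scalars and the lowest weights in $R\cup X_0$ have their sum in $[-n^{-\xi}N,-L]$.
Either {\rm(i)} all ordinary scalars are at most $n/2$, or {\rm(ii)} $N\le n^{2-(C+2)\xi}$ and no two free factors take an order at most $n^{1-C\xi}$.
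All proper nonempty sets are called admissible, and we put $\theta=n^{\zeta/4}$.

\smallskip\noindent
In both types the state splits along no admissible set, and:
\begin{itemize}
\item[(P)] Let $w\ge0$ be a sum of at most $\theta$ ordinary scalars. Merging between $1$ and $\theta$ members of $X$ to an order at most $w+\theta$, and then truncating at $-w$, kills the state.
\end{itemize}
\end{proposition}
\begin{proof}
For a given $y$ put $m=n^{1-(\kappa+1)y}$ and $\tau=mn^{-y}$. A {\it trial} consists of three rounds, each of $m$ steps, or of fewer if no further step is possible.
In a step of the first round we merge at most $2n^{\kappa y}$ free factors to the largest possible order $\le\tau$. The second round is the same, with $n^{0.6}$ instead of $\tau$.
In a step of the third round we merge at most $n^{\kappa y}$ free factors to an order at most $n^{1-Cy}$.
The trial succeeds if the third round is completed. Make a trial with $y=\zeta$, and if it fails, continue with a trial with $y=\xi$.

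\medskip\noindent
Case 1: a trial succeeds. Then its first round was completed too. By Lemma \ref{flex} that round gave $\gtrsim m$ forms with lengths in one dyadic interval between $n^{1-O(y)}$ and $\tau$.
Call them helpers. If the second round was completed, it gave $m/2$ forms with lengths in $[n^{0.1},n^{0.6}]$, the small helpers.

Apply Proposition \ref{reservoir}, with $S=1$, to the forms of the third round, and reduce the waste. We get a reservoir of size $\gtrsim m$ and bound $c_0=O(n^{1-Cy})$, and $N\le n^{2-Cy}$.
If the second round was not completed, the members of this reservoir exceed $n^{0.6}$. Apply Lemma \ref{clean} to all graphs of order at most $\theta$ on at most $\theta$ forms that are not helpers of either kind.
This costs at most $n^{1-y}$ forms, and by persistence it gives (P). Apply it also to the single helpers of both kinds, which costs a negligible fraction of them.
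Now divide first the small helpers and then the helpers, keeping the weights $\ge0$. The helpers then have lengths in $[b,4b]$, where $b=n^{1-O(y)}$. All centres are nonnegative.

We claim: however we merge helpers in sets of size $O(\lambda)$, and then fix all these factors and the small helpers, the resulting scalars have sum $\lesssim nc_0$.
Let $b'\lesssim b$ bound these scalars and all lengths involved. If the sum were larger, we could form $c_0$ disjoint lots, each consisting of truncated atoms of total order in $[\lambda n,2\lambda n]$ and
of enough of these scalars to bring its sum into $[-2b',-b')$. By Lemma \ref{lambert} some lots and at most $2b'$ reservoir scalars have sum zero.
This set and its complement both contain reservoir scalars of sum at least $b'$, so by Lemma \ref{divide} the state does not split along it. Contradiction.

Merge pairs of helpers by transvectants of index at least $b/10$ as long as possible. All weights of such a pair are at least $b/5$, so by the claim we use only a negligible fraction of the helpers.
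Fix these pairs, and then the small helpers. By Lemma \ref{tools}(i),(iii) the other helpers can be merged, in sets of size $O(\lambda)$, to a coherent set $R$ with $L\gtrsim mb$.
By the claim and (L), its level and the sum of its lowest weights are $\lesssim nc_0$, which is far below $L$.

Mark the reservoir, and the fixed small helpers if there are any. An admissible set had centre at least $n^{0.95}$ throughout, which suffices for dividing small helpers.
When helpers or their pairs were divided it had centre at least $n^{0.95}\cdot n^{0.1}/2>n$. The same holds for its complement. So the state does not split along it, and we have type S.

\medskip\noindent
Case 2: both trials fail. Apply Proposition \ref{reservoir} to $n^{1-\xi}$ free factors, with $y=\xi$, $B=n$ and $S=n^{2\xi/\gamma}$. In case (b) reduce the waste.
Since the second trial failed, the members of the reservoir exceed $n^{1-C\xi}$, and we have (i). In case (a) apply Lemma \ref{tools}(i),(v) to $n^{2-(C+2)\xi}/b$ of the forms found, and we have (ii).
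In both cases we have a plain state with scalars at most $\lambda n$, whose sum is $N_0=n^{2-O(\xi)}$.

Call a form or scalar ordinary if it was made, by merging and contraction only, from at most $n^{\zeta/2}$ factors that were free after the first trial. All but $n^{1-\zeta/3}$ factors are ordinary.
For these (P) holds. Indeed, let the forms be merged to order $J\in[w,w+\theta]$. Before contraction the scalars had a Cartan product $V_w$, and since the first trial failed, the projection
$V_w\otimes V_J\to V_{J-w}$ kills the state. On the top vector of $V_w$ this projection is the truncation of $V_J$ at $-w$.

Now put
\[
k=N_0n^{-1-2\xi},\quad k_1=kn^{-2\xi},\quad \rho=n^{1+\xi}/k_1,\quad b_1=n/\rho^2,\quad b_2=n/\rho .
\]
We make the following attempt with $b=b_1$, and if it fails, again with $b=b_2$. The atoms have total order at least $N_0/2$. Collect them into sets with total order in $[\lambda n,2\lambda n]$,
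and apply Lemma \ref{sunflower} to the $\lesssim k$ sets with fewest free factors. After merging we have $2k$ factors of centre 0 and equal length $\omega$, where $\lambda n\le\omega\lesssim n$, which can simultaneously be truncated at $-\omega$.
Truncate $k$ of them to scalars, the stock, and the other $k$ to length $b$, the helpers. Merge pairs of helpers by transvectants of index at least $b/10$. If this can be done $k_1$ times, the attempt fails.
Otherwise, by Lemma \ref{tools}(i),(iii), the remaining helpers can be merged, in sets of size $O(\lambda)$, to a coherent set $R$ with $L\ge kb/2$. If its level exceeds $L/100$, the attempt fails as well.

If an attempt does not fail, put the remaining factors made from helpers, and the forms that are not ordinary, into $X_0$. Since we only merged and truncated, the state is primitive, and we have type L.

It remains to show that the attempts cannot both fail. If they do, fix all factors made from helpers. For each attempt, using (L) if it failed in the second way, we get at least $k_1$ scalars of the form $-j\omega+e$,
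where $j=O(\lambda)$ is the number of helpers used and $b/200\le e\lesssim b$. Substituting such a scalar for $j$ scalars of the stock raises a sum by $e$.

Form a lot from $\lesssim\rho$ scalars of both stocks, truncated atoms of total order $\lesssim\rho n$, and enough positive scalars to bring the sum into $[-\lambda n,0)$.
Then $\lesssim\rho$ substitutions from the second attempt bring the sum within $\lesssim b_2$ below zero, and $\lesssim\rho$ from the first bring it within $\lesssim b_1$ of zero, on whichever side we like.
We take the total order of the atoms in a lot larger than twice the total length that its substituted factors had before they were fixed.
Since $k_1/\rho=n^\xi b_1$, we can form enough disjoint lots to apply Lemma \ref{lambert}, and find a union of lots with sum zero.
Before its atoms were truncated, the centre of this union was their total order. So at each division it had centre at least the length of any of its factors being divided, while its complement had centre at least $N_0/2$.
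This contradicts Lemma \ref{divide}.
\end{proof}

\section{Reading off weights}\label{read}
Take the state of Proposition \ref{frame}, and fix a representative $q\in M_{X\cup X_0}$ as in Section \ref{states}. Let $\phi$ be a functional on some $M_B$ that is nonzero on one weight only.
Its {\it cost} is the least $e$ with $\phi E^{e+1}=0$. Costs are subadditive under tensor products, and applying a functional of cost $e$ to some of the factors lowers the level of a vector by at most $e$.
Conversely, if we expand a vector of level $t$ along a factor of length $b$, then some coefficient has level at most $t+b$.

A {\it reading} is a partition of $X\cup X_0$ into {\it parts}, with such a functional on each part, such that their product is nonzero on $q$. It gives a list of integers with sum zero: the weights of the parts,
the scalars, and the lowest weights of the members of $R$. For a sublist $A$, let $L(A)$ be the total length of its members from $R$, and call the sum of the costs of its parts its cost.

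\begin{lemma}\label{nozero}
No admissible sublist $A$ of a reading has sum zero if $A$ has cost at most $L(A)$ and its complement has cost at most $L-L(A)$.
\end{lemma}
\begin{proof}
Let $B$ be the union of the parts in $A$. The weight space of $M_B/E^{L(A)+1}M_B$ concerned is a direct summand of $H(A)$, and the product of the functionals in $A$ is defined on it.
The same holds for the complement. So the state would split along $A$.
\end{proof}

Assign weights to the members of $X_0$ in such a way that the corresponding coefficient of $q$ has level at most $L/50$. All readings below contain these coefficient functionals.
An assignment of weights to some members of $X$ is {\it visible} if the corresponding further coefficient has level at most $L/10$. Put $\delta=n^{1+y}d/\eps=n^{O(y)}$.

\begin{lemma}\label{extend}
A visible assignment on $O(\eps/n)$ forms extends to a reading of cost $O(\eps)$ whose parts have size at most $\delta$.
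\end{lemma}
\begin{proof}
Let $q'$ be the coefficient, and $J$ the least order that occurs in it. Take a graph of order $J$, with components of order at most $\lambda n$, that does not annihilate $q'$.
If a component has size above $\delta$, cut and merge it as in Lemma \ref{tools}(ii), make the pieces into parts, and pass to a coefficient of least level along them. Repeat this with the remaining forms.
The pieces have total length $\lesssim nd/\delta=n^{-y}\eps$. So we end with a vector of level $t\le L/10+\eps$, and a graph all of whose components have size at most $\delta$.

Merge these components. Their total length is the least order $J$, so the vector becomes a nonzero multiple of $E^t$ times the bottom vector. Therefore every way of raising the lowest weights of the components by $2t$ in total gives a reading,
of cost at most $t+O(\eps)\le L/5$. It remains to show that $t=O(\eps)$.

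All other entries of the list have sum $J-2t$, and by Proposition \ref{frame} this is at least $-O(\eps)$. Share all entries evenly between two sides, with respect to the (lowest) weight, the length in $R$, the length of the components, and the marked sets.
Moving one odd entry if necessary, we find that on each side the sum is even and equal to $-t+o(\eps)$, and the components have total length at least $t-O(\eps)$.
If $t/\eps$ is large, we can therefore choose the reading so that both sides have sum zero. This contradicts Lemma \ref{nozero}.
\end{proof}

In particular such a visible assignment has level $O(\eps)$, so that its restrictions are visible. Expanding the functional on a part $B$ in coefficients, we also see that the assignment extends to a visible one on $B$,
whose weights on $B$ add up to the weight of that part.

Put $\delta'=\delta$ in type S and $\delta'=\delta n^{(C+1)\xi}$ in type L, and put
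\[
p=\eps/n^{1+y}\delta',\qquad s=d/p,\qquad r=pn^{-y}.
\]
Then $p$ and $r$ are $n^{1-O(y)}$, and $\delta'\le s=n^{O(y)}$.

\begin{lemma}\label{sparse}
There is an $h=n^{1-O(y)}$ such that in each visible assignment on $r$ forms some weight occurs more than $h$ times.
\end{lemma}
\begin{proof}
Suppose that each weight occurs at most $h$ times, and take a reading as in Lemma \ref{extend}. Share $R$ and the marked sets evenly into $r/3$ shares, and add to each share one of the $r$ forms.
We can do this greedily so that no sum occurs more than $h$ times, since at most $r/3h$ sums are ever forbidden, and they exclude at most $r/3$ forms.
Regard these shares as the distinguished terms in Lemma \ref{diverse}, with $K=n^{1+O(y)}$, and take $h$ as allowed there. We get an admissible sublist with sum zero, such that both it and its complement have length $\gtrsim L$ in $R$.
As the total cost is $O(n^{-y}L)$, this contradicts Lemma \ref{nozero}.
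\end{proof}

Choose a maximal visible assignment in which each weight occurs at most $h$ times, and call it the {\it first pool}. Let $W$ be the set of weights that occur $h$ times. Then $|W|\le r/h=n^{O(y)}$,
and visible extensions to $O(\eps/n)$ forms use only weights from $W$. Extend it by a maximal {\it second pool}, keeping it visible, in which each weight is given to at most $h$ free and at most $h$ other forms.
The pools have at most $3r$ members. Extend them to a reading by Lemma \ref{extend}.

For each further part choose a visible extension of the pools as explained above, and call its weights the {\it virtual weights} of the forms in that part. They lie in $[-n,n]$ and add up to the weight of the part.
By maximality each of them occurs at least $h$ times in the second pool, and on free forms if it belongs to a free form.

\begin{lemma}\label{short}
{\rm (i)} No nonempty list of $O(s\log n)$ virtual weights has a sum $-w$ such that $w=0$ or $2w$ is a sum of $O(s\log n)$ ordinary scalars.

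{\rm (ii)} In type {\rm L(ii)}, the virtual weights of free forms have absolute value at least $n^{1-C\xi}/3$.
\end{lemma}
\begin{proof}
Take a list of $O(s\log n)$ virtual weights, with sum $-w$. Let $Y$ be a subset of the second pool that carries two copies of it, and let $e\otimes e$ be the corresponding monomial.
Project $e$ nontrivially to some $V_J$. By (C) there is a graph of order $2|w|$ on $Y$ whose coefficient of weight $-2w$ is nonzero on $e\otimes e$.
Precede it, on each member of $Y$, by a polynomial of degree below $|W|$ in the weight operator that vanishes on all of $W$ except the weight assigned to that member.

Apply the resulting functional $\phi$ to the coefficient of $q$ given by $X_0$ and the first pool. The other monomials with weights in $W$ contribute nothing, and those with a weight outside $W$ contribute vectors of level above $L/10$.
So the result has level at most $L/10$. On the other hand, $\phi$ is a combination of coefficients of weight $-2w$ of graphs of order at most $2|w|+2|Y||W|$.
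If all these graphs, followed by truncation at $-2w$, killed the state, the result would have level at least $L-O(\eps)$. So one of them does not kill it.

Now $2|Y||W|=n^{O(y)}\le\theta$ by the choice of $C_1$ and $\zeta/\xi$. So (i) follows from (P). For (ii) take a list with one term, and $Y$ consisting of two free forms.
\end{proof}

\section{Finding a zero sum}\label{end}
We now prove the upper bounds of Theorem \ref{main}. Put $\eta=\xi/4$, and let $\Delta=n$ for even $n$ and $\Delta=2n$ for odd $n$. Suppose that $d\ge(1+n^{-\eta})\Delta$.
We shall find a sublist of the above reading that contradicts Lemma \ref{nozero}.

\medskip\noindent
{\it Bundles.} We form $p$ bundles. In type S share evenly the members of $R$ and all scalars, with respect to weight, length and the marked sets, and add the one large scalar to some bundle afterwards.
As $C$ is large, each bundle has its sum in $[0,n]$. In type L share evenly $R$, $X_0$ and the scalars that are not ordinary, with respect to weight, length in $R$, and cost. The shares have negative sums.
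Add ordinary scalars to each until its sum is positive. In both types a bundle has length at least $L/2p$ in $R$, has cost $O(\eps/p)$, and meets each marked set.

\medskip\noindent
{\it Steps and packets.} The steps are the sums of the bundles, the remaining scalars, the weights in the pools, and the virtual weights. They add up to zero. Except in type L(ii) they lie in $[-n,n]$.
In that case let the virtual weights of one part form a packet, and let every other step be a packet by itself.

In type L(ii) some steps may lie in $(n,\lambda n]$, and these have sum at most $N\le n^{2-(C+2)\xi}$. Call a virtual weight below $-n^{1-C\xi}/32$ useful. By Lemma \ref{short}(ii), and since the steps add up to zero,
the useful weights have total absolute value at least $dn^{1-C\xi}/16\ge n^\xi N$. Collect parts that contain useful weights into packets, in each of which this total lies in $[2\lambda n,2\lambda n+\delta n]$.
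Such a packet has at most $\delta'$ entries, and there are far more than $p$ of them. Distribute the large steps over these packets, with at most one bundle in each, and combine each large step with useful weights of its packet
into one step in $(0,n]$. There is ample room for this, and it uses $O(n^{1-2\xi})$ virtual weights. The other packets are as before.

In all cases there are now at least $d(1-2n^{-y/2})$ steps, all in $[-n,n]$, and all even if $n$ is even.

\medskip\noindent
{\it Groups and districts.} Share the packets evenly into $p$ groups, each with one bundle, $O(s)$ further entries, and cost $O(\eps/p)$.
Share the groups evenly into $n^{1/2}$ districts, with respect to their number, and to the number of copies of each weight from the second pool.
Order the steps by Lemma \ref{order}, applied to packets, groups and districts.

Set aside the last $n^{-\eta}d/4$ steps. They include $\Omega(n^{1/2-\eta})$ whole districts, hence $\Omega(n^{-\eta}p)$ bundles, and $\Omega(n^{-\eta}h)$ {\it spare} pool forms for each value of a virtual weight.

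\medskip\noindent
{\it Loops.} The partial sums of the other steps take at most $\Delta$ values. Go from the start to the last visit of the same height, take one step, and repeat.
This gives disjoint intervals with sum zero, the loops, that cover all but $\Delta$ of these steps, and so at least $n^{-\eta}d/5$ steps.
Only $O(1)$ groups are open at the ends of a loop. So a loop with $j$ bundles meets $j+O(1)$ groups, and has $O((j+1)s)$ entries outside its bundles.

Loops that have no bundle but do have a pool form cover $O(rs)=O(n^{-y}d)$ steps. A loop with neither consists of virtual weights and ordinary scalars, and by Lemma \ref{short}(i) it does contain scalars.
There are only $O(\log n)$ such loops. Otherwise two disjoint nonempty sets of $O(\log n)$ of them would have the same sum $w$ of scalars, and the virtual weights in one of these sets would contradict Lemma \ref{short}(i).
It follows that the loops contain $\Omega(n^{-\eta}p)$ bundles. Choose at most $\lceil n^{0.95}\rceil$ loops, each with a bundle, that together contain at least $n^{0.95}$ bundles.

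In each chosen loop, $O(\delta')$ virtual weights belong to parts that do not lie entirely inside it. Replace these by spare forms of the same weight; there are enough, since $\delta'n^{0.95}=o(n^{-\eta}h)$.
We obtain a true sublist $A$ of the reading, with sum zero. If it contains $j$ bundles, its cost is $O(j\eps/p+j\delta'n)=O(j\eps/p)$, while $L(A)\ge jL/2p$.
Its complement has cost $O(\eps)$, and contains the bundles set aside, which have length $\Omega(n^{-\eta}L)$ in $R$. Both contain at least $n^{0.95}$ bundles, so $A$ is admissible.
Since $\eps=n^{-y}L$ and $\eta<y$, this contradicts Lemma \ref{nozero}.

Hence $d<(1+n^{-\eta})\Delta$ for all large $n$, and Theorem \ref{main} is proved. \qed

\end{document}
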